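\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\sCl}{\mathcal C\ell}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Abelian Quotient Singularities and Global Quotients by Finite Groups}
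\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Geraschenko and Satriano proved that a quasi-projective variety with tame abelian quotient singularities is the quotient of a smooth variety by a finite \emph{abelian} group exactly when its Weil divisors generate all of its local class groups. We ask whether a condition is still needed once \emph{arbitrary} finite groups are allowed, and we show that it is. In every sufficiently large dimension, there is a complex projective variety with abelian quotient singularities which is not the quotient of a smooth variety by any finite group.

The obstruction is the monodromy of the local class groups along the singular locus. In the other direction, we show that for threefolds the condition on divisors can be weakened: it is enough that the sheaf of local class groups be generated by global sections.
\end{abstract}

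\tableofcontents

\section{Introduction}

This paper concerns a local-to-global problem for varieties with abelian quotient singularities. A variety $X$ over an algebraically closed field has \emph{tame abelian quotient singularities} if, \'etale locally, it has the form $U/G$ with $U$ smooth and $G$ finite abelian of order prime to the characteristic. We call $X$ a \emph{global quotient} if $X=U/G$ for a smooth variety $U$ and some finite group $G$. Fulton asked whether varieties with quotient singularities are global quotients \cite[Question 1.1]{GS}.

Suppose $X$ is quasi-projective with tame abelian quotient singularities. The main theorem of Geraschenko and Satriano \cite[Theorem 1.2]{GS} says that $X$ is a global quotient by an abelian group if and only if it is a geometric quotient of a smooth variety by a torus, and that this happens if and only if
\begin{equation}\label{eq:divisors}
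\Cl(X)\longrightarrow \Cl(\widehat\OO_{X,x})\ \text{ is surjective for every closed point }x\in X.
\end{equation}
When (\ref{eq:divisors}) fails, their theorem rules out abelian groups and says nothing about the others.

\begin{question}\label{q:main}
Let $X$ be a quasi-projective variety with tame abelian quotient singularities. Is $X$ a global quotient, by a possibly non-abelian group, whether or not $(\ref{eq:divisors})$ holds?
\end{question}

Our main result is that the answer is ``no'', even for projective varieties.

\begin{theorem}\label{thm:main}
In every sufficiently large dimension, there is a complex projective variety $X$ with the following properties.
\begin{enumerate}
\item $X$ has only abelian quotient singularities.
\item $X$ is not the quotient of a smooth variety by any finite group.
\item More precisely, $X$ has an open subvariety $X^\circ$ which is not a global quotient, and all of whose singularities are cyclic quotient singularities of the prime order $521$.
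\end{enumerate}
\end{theorem}

\begin{remark}[The idea of the proof]
Theorem \ref{thm:main} is deduced from a general obstruction, Theorem \ref{thm:obstruction}. We take $X^\circ=P^\circ/SL_5$, where $P^\circ$ is open in a complete intersection and the non-trivial stabilizers are conjugates of a cyclic group $\langle z\rangle$. A presentation $X^\circ=U/G$ gives a smooth $G$-cover of $P^\circ$ on which $SL_5$ acts freely. If the preimage of the fixed locus of $z$ is irreducible, then $z$ acts on it as a single element of $G$. This is impossible when $z$ is conjugate to a different power of itself.

The preimage is connected by a Bertini theorem. Since the stabilizers are abelian, however, nothing local prevents its components from crossing. We use the classification of reflection groups to show that a crossing produces an immersed subvariety of codimension $2$ in $P^\circ$. We then exclude this subvariety by computing its Picard group.
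\end{remark}

Although (\ref{eq:divisors}) cannot simply be dropped, it can be weakened in low dimension. Let $\sCl_X$ be the sheaf associated to $X'\mapsto \Cl(X')$ on the \'etale site of $X$. Its stalks at closed points are the groups $\Cl(\widehat\OO_{X,x})$, and there is an exact sequence (see \S\ref{subsec:class})
\begin{equation}\label{eq:leray}
\Cl(X)\longrightarrow H^0(X,\sCl_X)\longrightarrow H^2(X,\GG_m).
\end{equation}
So (\ref{eq:divisors}) can fail for two reasons. A local class may not extend to a global section of $\sCl_X$, or a global section may have a non-zero Brauer class. The variety of Theorem \ref{thm:main} fails for the first reason (Remark \ref{rmk:monodromy}). For threefolds, non-abelian groups always overcome the second.

\begin{theorem}\label{thm:threefolds}
Let $X$ be a quasi-projective threefold with tame abelian quotient singularities over an algebraically closed field. If $\sCl_X$ is generated by global sections, then $X=U/G$, where $U$ is a smooth quasi-projective variety and $G$ is a subgroup of a wreath product $A\wr S_d$ with $A$ finite abelian.
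\end{theorem}

\begin{remark}
The hypothesis of Theorem \ref{thm:threefolds} can be checked on the singular locus alone. For instance, it holds if this locus is a disjoint union of points and smooth curves, and along each curve $X$ is \'etale locally the product of a line with a singularity $\frac1n(1,a)$, where $a=1$ or $a^2\not\equiv1 \pmod n$. Indeed, the weights $\{\chi,\chi^a\}$ on the normal space then determine the generator $\chi$ of the local class group. The hypothesis is strictly weaker than (\ref{eq:divisors}). An example is the product of $\PP^1$ with a very general one-nodal complex quartic surface, on which every Weil divisor is Cartier.
\end{remark}

\begin{remark}
The surface $\PP^2/A_5$ is proposed in \cite[\S5.1]{GS} as an example where (\ref{eq:divisors}) fails. We do not use it. The group $\{\pm1\}\times A_5$ is a reflection group with degrees $2,6,10$, so this surface is $\PP(1,3,5)$, which is toric and does satisfy (\ref{eq:divisors}). The conclusion drawn there, that abelian singularities need not come from a global abelian quotient, is correct, and Theorem \ref{thm:main} strengthens it.
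\end{remark}

Two weaker forms of Question \ref{q:main} have long been known to have positive answers. By Edidin, Hassett, Kresch and Vistoli \cite[Corollary 2.20]{EHKV}, a complex variety with quotient singularities is the quotient of a smooth space by a linear algebraic group. By Kresch and Vistoli \cite{KV}, if it is quasi-projective, it has a finite cover by a smooth variety. Theorem \ref{thm:main} shows that this cover cannot always be made Galois, even when all local groups are abelian. The proof of Theorem \ref{thm:threefolds} combines the slicing method of \cite{KV} with the classical observation that generic projections of surfaces have smooth Galois closures \cite{MT,Liedtke}.

\begin{remark}[What we do not settle]
Our examples have dimension at least several thousand, and their singular loci have positive dimension. We do not know the least dimension in which Question \ref{q:main} has a negative answer. Nor do we know whether Theorem \ref{thm:threefolds} holds in higher dimension, even for isolated singularities.
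\end{remark}

\section{An obstruction to smooth Galois covers}\label{sec:obstruction}

The goal of this section is Theorem \ref{thm:obstruction}. In \S\S\ref{sec:obstruction}--\ref{sec:example} we work over $\CC$. Varieties are irreducible, $\PP(V)$ is the space of lines in $V$, and the empty set has dimension $-1$. We fix a prime $r>126$.

\begin{definition}
A linear automorphism of order dividing $r$ is \emph{sparse} if at least two primitive $r$-th roots of unity are not among its eigenvalues.
\end{definition}

Sparseness passes to duals and to invariant subquotients.

\subsection{Background on reflection groups}

Let $M$ be a vector space and $W\subset GL(M)$ a finite group. By the Chevalley--Shephard--Todd theorem, $M/W$ is smooth if and only if $W$ is generated by complex reflections. In that case $M=M^W\oplus\bigoplus M_i$ and $W=\prod W_i$, where each $W_i\subset GL(M_i)$ is an irreducible reflection group.

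By the Shephard--Todd classification \cite{ST,LT}, an irreducible reflection group of rank at least $2$ is one of the following.
\begin{itemize}
\item The symmetric group $S_n$ acting on $\CC^{n-1}$, with $n\ge3$. Its degrees are $2,\dots,n$.
\item A monomial group $G(m,p,n)$ acting on $\CC^n$, with $m,n\ge2$ and $p\mid m$. Its basic invariants are
\[
e_j=e_j(x_1^m,\dots,x_n^m)\quad(1\le j\le n-1),\qquad f=(x_1\cdots x_n)^{m/p},
\]
where $e_j$ denotes the elementary symmetric function. Its reflecting hyperplanes are $x_a=\xi x_b$ with $\xi^m=1$, together with $x_a=0$ if $p<m$.
\item One of $34$ exceptional groups. Each has at most $126$ reflecting hyperplanes, and degrees at most $60$.
\end{itemize}
The coordinate lines form the only system of imprimitivity of an irreducible $G(m,p,n)$, except for the five groups $G(2,1,2)$, $G(4,4,2)$, $G(4,2,2)$, $G(3,3,3)$ and $G(2,2,4)$; see \cite[Chapter 2]{LT}.

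\begin{lemma}\label{lem:normalizer}
Let $W\subset GL(M)$ be an irreducible reflection group, and let $g\in GL(M)$ normalize $W$, with $g^r\in W$. Suppose $g$ is sparse on the cotangent space of $M/W$ at the origin. Then one of the following holds.
\begin{enumerate}
\item[(a)] $g$ acts trivially on $M/W$.
\item[(b)] The origin is the only fixed point of $g$ on $M/W$.
\item[(c)] $W=G(m,p,n)$ with $n\ge2$ and $r\mid m$, and $g$ fixes $e_1,\dots,e_{n-1}$ and multiplies $f$ by a scalar different from $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We are free to replace $g$ by any element of $gW$. In rank one, (a) or (b) holds trivially.

Suppose $W$ is exceptional or is one of the five groups above. Replacing $g$ by $g^u$ for a suitable $u\equiv1\pmod r$, we may assume that its order is a power of $r$. There are fewer than $r$ reflecting hyperplanes, so $g$ preserves each of them. A reflection in $W$ is determined by its hyperplane and its determinant, so $g$ commutes with $W$ and is a scalar. No degree of $W$ is divisible by $r$. Hence (a) holds if this scalar is $1$, and (b) holds otherwise.

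Suppose $W=S_n$. An automorphism of $S_n$ preserving the set of transpositions is inner, so we may assume $g$ multiplies linear forms by a scalar $\lambda$. It multiplies the basic invariants by $\lambda^2,\dots,\lambda^n$. Since $\lambda^{2r}=\lambda^{3r}=1$, we have $\lambda^r=1$. If $\lambda=1$, then (a) holds. Otherwise sparseness forces $n<r$, and (b) holds.

For the remaining groups $G(m,p,n)$, the matrix $g$ is monomial, so we may assume it is diagonal. It conjugates each transposition into $W$, so the ratios of its entries are $m$-th roots of unity. Thus $g$ multiplies all the $x_i^m$ by a single scalar $\mu$. It multiplies $e_j$ by $\mu^j$, and $f$ by a scalar $\eta$ with $\eta^p=\mu^n$. We have $\mu^r=\eta^r=1$. If $\mu\neq1$, then sparseness forces $n<r$, so none of $\mu,\dots,\mu^{n-1},\eta$ is $1$, and (b) holds. If $\mu=\eta=1$, then (a) holds. If $\mu=1\ne\eta$, then $r\mid p$, and (c) holds.
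\end{proof}

\begin{lemma}\label{lem:flat}
Let $W\subset GL(M)$ be a reflection group, and let $F\subset M$ be a subspace of codimension $2$ lying on more than $126$ reflecting hyperplanes. Then the image of $F$ in $M/W$ is smooth.
\end{lemma}
\begin{proof}
The intersection of reflecting hyperplanes from two different irreducible factors lies on no third reflecting hyperplane. So we may assume $W$ is irreducible, and it is then not exceptional. In the infinite families, the only subspaces of codimension $2$ lying on more than three reflecting hyperplanes are of the form $x_a=x_b=0$ for $G(m,p,n)$. At least two coordinates vanish exactly when $0$ is a multiple root of $\prod(t-x_i^m)$. The image of $F$ is therefore the coordinate subspace $e_{n-1}=f=0$.
\end{proof}

\subsection{Background on subvarieties of small codimension}

We use four known theorems. Let $\Sigma$ be a projective variety and $\nu\colon\Sigma\to\PP^s$ a finite morphism.
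\begin{enumerate}
\item[(L1)] The preimage of every linear subspace of codimension less than $\dim\Sigma$ is non-empty and connected \cite[\S3.3]{Laz}.
\item[(L2)] (Fulton--Hansen) If $\nu$ is unramified and $2\dim\Sigma>s$, then $\nu$ is a closed embedding \cite{FH}, \cite[\S3.4]{Laz}.
\item[(L3)] (Barth--Larsen) If $\Sigma$ is smooth, $\nu$ is an embedding and $2\dim\Sigma\ge s+2$, then $\Pic(\Sigma)$ is generated by $\OO(1)$ \cite{Larsen}, \cite[\S3.2]{Laz}.
\item[(L4)] (Ravindra--Srinivas) If $\Sigma$ is normal of dimension at least $4$, and $\Sigma'$ is the preimage of a general hyperplane, then $\Cl(\Sigma)\to\Cl(\Sigma')$ is an isomorphism \cite[Theorem 1]{RS}.
\end{enumerate}

\begin{lemma}\label{lem:pic}
Let $c\ge0$, and let $\partial\subset\PP^n$ be a closed subset of codimension at least $2c+7$. Let $\Sigma$ be a smooth variety of dimension $n-c-2$, and let $\nu\colon\Sigma\to\PP^n\smallsetminus\partial$ be finite and unramified. Then $\Pic(\Sigma)$ is generated by $\nu^*\OO(1)$.
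\end{lemma}
\begin{proof}
Let $\overline\Sigma$ be the normalization of the closure of $\nu(\Sigma)$ in $\CC(\Sigma)$. It is finite over $\PP^n$, and $\Sigma$ is the preimage of $\PP^n\smallsetminus\partial$. Cut successively by general hyperplanes, down to a linear space $\PP^{2c+6}$. This space misses $\partial$. By Bertini's theorems, its preimage $\Sigma'$ is a smooth projective variety of dimension $c+4$, and the intermediate sections are normal varieties. By (L2), $\Sigma'$ is embedded in $\PP^{2c+6}$. By (L3), its class group is generated by $\OO(1)$. By (L4), the same holds for $\Cl(\overline\Sigma)$, which surjects onto $\Pic(\Sigma)$.
\end{proof}

\subsection{Statement and proof of the obstruction}

\begin{theorem}\label{thm:obstruction}
Let $\Gamma$ be a connected linear algebraic group with no non-trivial characters, and let $V$ be a representation of $\Gamma$. Let $z\in\Gamma$ have prime order $r>126$ and be sparse on $V$. Let $P\subset\PP(V)$ be an invariant closed subvariety of codimension $c$, let $P^\circ\subset P$ be a smooth invariant open subset, and put $\partial=P\smallsetminus P^\circ$. Assume that
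\begin{enumerate}
\item[(i)] $\partial$ has codimension at least $2c+7$ in $\PP(V)$, and
\item[(ii)] $\partial\cap\PP(V^z)$ has codimension at least $c+2$ in $\PP(V^z)$.
\end{enumerate}
Let $Y$ be a smooth variety with commuting actions of $\Gamma$ and a finite group $G$. Suppose $\pi\colon Y\to P^\circ$ is a $\Gamma$-equivariant finite morphism identifying $P^\circ$ with $Y/G$. Then
\[
\widetilde S=\pi^{-1}\bigl(P^\circ\cap\PP(V^z)\bigr)
\]
is non-empty and irreducible. If $w\in\Gamma$ normalizes $\langle z\rangle$, then $z$ and $wzw^{-1}$ act in the same way on the points of $\widetilde S$.
\end{theorem}

\begin{proof}
We may assume $G$ acts faithfully. Put $S=P^\circ\cap\PP(V^z)$, and give $\widetilde S$ its reduced structure.

\medskip
\textbf{(1: local structure)} Let $y\in\widetilde S$, let $M=T_yY$, and let $W\subset G$ be the stabilizer of $y$. Since $z$ fixes $\pi(y)$, there is some $g_0\in G$ such that $g=g_0z$ fixes $y$. Then $g$ normalizes $W$, and $g^r=g_0^r\in W$. Linearizing the finite group $\langle W,g\rangle$, we identify the analytic germ of $\pi$ at $y$ with that of $M\to M/W$ at the origin. Under this identification, $z$ acts on $M/W$ as $g$ does. Since $P^\circ$ is smooth, $W$ is a reflection group. Write $M=M^W\oplus\bigoplus M_i$ and $W=\prod W_i$ as above.

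As a representation of $\langle z\rangle$, the tangent space of $P^\circ$ at $\pi(y)$ is a subquotient of $V$. So $g$ is sparse on the cotangent space of $M/W$. Now $g$ permutes the $M_i$, in orbits of length $1$ or $r$. An orbit of length $r$ would make every $r$-th root of unity an eigenvalue. Hence $g$ preserves each $M_i$, and Lemma \ref{lem:normalizer} applies to each factor.

\medskip
\textbf{(2: no factor is of type (c))} Suppose $W_i=G(m,p,n)$ is of type (c). Let $W'=G(m,p,2)\subset W_i$ act on the first two coordinates, and let $F$ be the connected component of $Y^{W'}$ through $y$. It is smooth of codimension $2$. It is $\Gamma$-invariant, because $\Gamma$ is connected and commutes with $W'$.

The isomorphism class of the representation of $W'$ on $T_{y'}Y$ is constant for $y'\in F$. So $T_{y'}F$ lies on at least $m\ge r$ reflecting hyperplanes of the stabilizer of $y'$ in $G$. By Lemma \ref{lem:flat}, the image under $\pi$ of the germ $(F,y')$ is smooth. Every analytic branch of $\pi(F)$ is such an image. The normalization $\Sigma$ of $\pi(F)$ is therefore smooth, and $\nu\colon\Sigma\to P^\circ$ is finite and unramified. The action of $\Gamma$ lifts to $\Sigma$, and linearizes the line bundle
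\[
\mathcal N=\det\bigl(\nu^*T_{P^\circ}/T_\Sigma\bigr).
\]

The branch $\pi(F,y)$ is given by $e_{n-1}=f=0$. It is preserved by $z$, so $z$ fixes the corresponding point $\sigma\in\Sigma$. Since $z$ fixes $e_{n-1}$ and multiplies $f$ by a scalar different from $1$, it acts non-trivially on the fiber $\mathcal N_\sigma$.

On the other hand, $\mathcal N\cong\nu^*\OO(j)$ for some $j$, by (i) and Lemma \ref{lem:pic}. As $\Gamma$ is connected and has no non-trivial characters, a line bundle on $\Sigma$ has at most one $\Gamma$-linearization \cite[Proposition 1.4]{GIT}. So this isomorphism is equivariant. But $z$ acts trivially on the fiber of $\OO(j)$ at every point of $\PP(V^z)$. This is a contradiction.

\medskip
\textbf{(3: $\widetilde S$ is smooth and connected)} Near $\pi(y)$, the set $S$ is the fixed locus of $g$ on $M/W$. By the first two steps, its preimage in $M$ is the linear subspace
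\[
(M^W)^g\oplus\bigoplus_{W_i\text{ of type (a)}}M_i.
\]
So $\widetilde S$ is smooth.

By (ii), a general linear subspace $\Lambda\subset\PP(V^z)$ of dimension $c+1$ misses $\partial$. Its codimension in $\PP(V)$ is $\dim P-1$. Applying (L1) to the normalization of $P$ in $\CC(Y)$, we see that $\pi^{-1}(\Lambda)\subset\widetilde S$ is non-empty and connected.

Every irreducible component of $P\cap\PP(V^z)$ has codimension at most $c$ in $\PP(V^z)$. It therefore meets $\Lambda$, necessarily at a point of $P^\circ$. So every irreducible component of $S$ meets $\Lambda$. Since $S$ is topologically the quotient of $\widetilde S$ by $G$, each connected component of $\widetilde S$ has open and closed image in $S$, and hence meets $\pi^{-1}(\Lambda)$. Thus $\widetilde S$ is connected. Being smooth, it is irreducible.

\medskip
\textbf{(4: conclusion)} The closed sets $\{y\in\widetilde S: zy=hy\}$, for $h\in G$, cover $\widetilde S$. By irreducibility, $z$ acts on $\widetilde S$ as a single element $h\in G$. An element $w$ normalizing $\langle z\rangle$ preserves $V^z$, and hence $\widetilde S$. For $y\in\widetilde S$ we get $wzw^{-1}y=whw^{-1}y=hy$.
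\end{proof}

\section{Answering Question \ref{q:main} negatively: proof of the main theorem}\label{sec:example}

In \S\ref{subsec:rep} we choose $\Gamma$, $V$ and $z$. In \S\ref{subsec:open} we choose $P$ and apply Theorem \ref{thm:obstruction}. In \S\ref{subsec:compactify} we compactify. The purpose of passing from $\PP(V)$ to a complete intersection $P$ is to remove the points at which the closure of the singular locus would acquire non-abelian local groups.

Throughout, a \emph{stable} point is one represented by a vector with closed orbit and finite stabilizer.

\subsection{The representation}\label{subsec:rep}

Let $E$ have basis $x_i$, $i\in\ZZ/5$, with dual basis $\xi_i$. Let $\Gamma=SL(E)$, with diagonal torus $T$. The number
\[
r=521=1-5+5^2-5^3+5^4
\]
is prime, and $-5$ has order $5$ modulo $r$. Fix a primitive $r$-th root of unity $\zeta$, and define $z,w\in\Gamma$ by
\[
zx_i=\zeta^{(-5)^i}x_i,\qquad wx_i=x_{i-1}.
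\]
These are the classical symmetries of the Klein sextic $\sum x_i^5x_{i+1}$. They satisfy $wzw^{-1}=z^{-5}$.

The eigenvalues of $z$ are distinct, so its centralizer is $T$. A power $z^b$ has the same eigenvalues as $z$ only if $b$ is a power of $-5$ modulo $r$. So the normalizer of $\langle z\rangle$ is $N=T\rtimes\langle w\rangle$.

Let $V_0=\Sym^6E\oplus\Sym^6E^*$ and $d=\dim V_0^z$. The space $V_0^z$ contains the ten monomials $x_i^5x_{i+1}$ and $\xi_i^5\xi_{i+1}$, so $d\ge10$. The only weight of $T$ fixed by $w$ is zero, and zero is not a weight of $V_0$ because $5\nmid 6$. So $\langle w\rangle$ permutes the weights of $V_0^z$ freely, and $5\mid d$. Put
\[
D=d(d+1),\qquad c=\frac D5+4,\qquad V=V_0^{\oplus(d+1)}\oplus(E\oplus E^*)^{\oplus(2c+16)}.
\]
Then $V^z=(V_0^z)^{\oplus(d+1)}$ has dimension $D\ge110$. Since $\dim V_0=420$, the element $z$ has at most $430$ distinct eigenvalues on $V$. In particular, it is sparse on $V$.

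Let $\Omega_1\subset\PP(V)$ be the open set where the last $2c+16$ components span $E\oplus E^*$. Its complement has codimension $2c+7$. Let $\Omega_2\subset\PP(V^z)$ be the open set where the $d+1$ components span $V_0^z$. Its complement has codimension $2$ in $\PP(V^z)$.

\begin{lemma}\label{lem:rep}\leavevmode
\begin{enumerate}
\item The points of $\Omega_1$ are stable, with trivial stabilizer.
\item The points of $\Omega_2$ are stable, with stabilizer $\langle z\rangle$.
\item The unstable points of $\PP(V^z)$ have codimension at least $c+2$ in $\PP(V^z)$.
\item The set $B\subset\PP(V^z)$ of points fixed by some element of $N\smallsetminus T$ has dimension less than $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Every non-trivial one-parameter subgroup has weights of both signs on $E$, so the points of $\Omega_1$ are stable by the Hilbert--Mumford criterion. An element fixing such a point acts on $E\oplus E^*$ by a scalar $\lambda$. Then $\lambda=\lambda^{-1}$ and $\lambda^5=1$, so $\lambda=1$.

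2. An element fixing a point of $\Omega_2$ acts on $V_0^z$ by a scalar $\lambda$. By unique factorization of the monomials $x_i^5x_{i+1}$, it is diagonal, say with entries $t_i$. We have $t_i^5t_{i+1}=\lambda$, and the dual monomials give $\lambda=\lambda^{-1}$. Taking the product over $i$ gives $\lambda^5=1$, so $\lambda=1$. Now $t_{i+1}=t_i^{-5}$ and $1=\prod t_i=t_0^{521}$. The stabilizer is therefore $\langle z\rangle$.

By Luna's criterion \cite{Luna75}, for $v\in V^z$ the orbit $\Gamma v$ is closed if and only if $Nv$ is closed, that is, if and only if $Tv$ is closed. If $[v]\in\Omega_2$, then every weight of $V_0^z$ occurs in $v$. This set of weights is preserved by negation, so $Tv$ is closed.

3. Let $v\in V^z$ be unstable, and let $Tv'$ be the closed orbit in $\overline{Tv}$. By Luna's criterion, $\Gamma v'$ is a closed orbit in $\overline{\Gamma v}$, so $v'=0$. Hence the weights occurring in $v$ lie in an open half-space. Opposite weights have equal multiplicities in $V^z$. So $v$ lies in one of finitely many subspaces of codimension at least $D/2$, and $D/2\ge D/5+6=c+2$.

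4. An element of $N\smallsetminus T$ permutes the weights of $V^z$ in cycles of length $5$. So each of its eigenspaces on $V^z$ has dimension at most $D/5$. Since $\dim N=4$, we get $\dim B\le 4+(D/5-1)=c-1$.
\end{proof}

\subsection{A variety with cyclic singularities}\label{subsec:open}

Choose a degree in which the $\Gamma$-invariant forms on $V$ have no common semistable zero. Let $P\subset\PP(V)$ be cut out by $c$ general invariant forms of this degree. Write $P^{ss}$ for its semistable locus. By Bertini's theorem and Lemma \ref{lem:rep}(4):
\begin{itemize}
\item $P^{ss}$ is smooth of codimension $c$ in $\PP(V)$;
\item $P^{ss}\cap(\PP(V^z)\smallsetminus\Omega_2)$ has codimension at least $c+2$ in $\PP(V^z)$;
\item $P^{ss}\cap B=\varnothing$.
\end{itemize}
The unstable locus misses $\Omega_1$, so it has codimension at least $2c+7$ in $\PP(V)$. Hence $P$ is a complete intersection of codimension $c$ which is regular in codimension one. It is therefore normal and connected, and so irreducible.

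Let $P^\circ$ be the set of stable points of $P$ which either have trivial stabilizer or lie in $\Gamma\cdot\Omega_2$. This set is open by Luna's slice theorem \cite{Luna73}. Indeed, trivial stabilizer is an open condition on the stable locus. In a sufficiently small slice at a point of $\Omega_2\cap P$, every point with non-trivial stabilizer is fixed by $z$ and lies in $\Omega_2$.

The geometric quotient $X^\circ=P^\circ/\Gamma$ is a quasi-projective variety. Its singularities are cyclic quotient singularities of order $521$.

\begin{proposition}\label{prop:open}
$X^\circ$ is not a global quotient.
\end{proposition}
\begin{proof}
The set $\partial=P\smallsetminus P^\circ$ misses $\Omega_1$, so hypothesis (i) of Theorem \ref{thm:obstruction} holds. It also misses $\Omega_2$, so hypothesis (ii) holds by Lemma \ref{lem:rep}(3) and the choice of $P$.

Suppose $X^\circ=U/G$, with $U$ smooth and $G$ finite and acting faithfully. The stack $\X=[P^\circ/\Gamma]$ is a smooth separated Deligne--Mumford stack. Its stabilizers are trivial outside a closed subset of codimension at least $2$, so it is the canonical stack of $X^\circ$. By the universal property of canonical stacks \cite[Theorem 4.6]{FMN}, every dominant codimension-preserving morphism to $X^\circ$ from a smooth Deligne--Mumford stack with trivial generic stabilizer factors through $\X$. In particular, we obtain a morphism $[U/G]\to\X$ over $X^\circ$.

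Let $Y=U\times_\X P^\circ$. It is a $\Gamma$-torsor over $U$, so it is a smooth variety on which $\Gamma$ acts freely. It carries a commuting action of $G$. The projection $Y\to P^\circ$ is finite, is $G$-invariant, and is generically a $G$-torsor. Since $P^\circ$ is normal, $Y/G=P^\circ$.

By Theorem \ref{thm:obstruction}, the elements $z$ and $wzw^{-1}=z^{-5}$ agree on a non-empty subset of $Y$. So $z^6\neq1$ has a fixed point, which contradicts freeness.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:compactify}

We use Kirwan's partial desingularization \cite{Kirwan}; see \cite{ER} for a version requiring only that the semistable locus be smooth. It gives a smooth $\Gamma$-variety $P_1$ and an equivariant morphism $P_1\to P^{ss}$ which is an isomorphism over the stable locus. The action on $P_1$ is proper, with finite stabilizers, and $P_1/\Gamma$ is projective.

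By equivariant embedded resolution, we may blow up smooth invariant centers outside $P^\circ$ to obtain $P_2\to P_1$ such that $P_2\smallsetminus P^\circ$ is a simple normal crossing divisor. The action on $P_2$ is still proper. A power of an equivariant relatively ample line bundle descends to the quotient, so
\[
X=P_2/\Gamma
\]
is projective. It contains $X^\circ$ as an open subvariety.

The next lemma adapts an argument of Reichstein and Youssin \cite{RY}, who treat actions that are free away from the boundary.

\begin{lemma}\label{lem:abelian}
Every stabilizer of $\Gamma$ on $P_2$ is abelian.
\end{lemma}
\begin{proof}
Let $H$ be the stabilizer of $u\in P_2$. Since $\Gamma$ is connected, it preserves each component of the boundary $P_2\smallsetminus P^\circ$. So $H$ acts on the normal lines $L_1,\dots,L_j$ of the components through $u$. Let $H_0\subset H$ be the kernel of the action on $\bigoplus L_i$. If $H_0$ is trivial, then $H$ is abelian.

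Suppose $H_0$ is non-trivial, and let $R$ be the connected component of $P_2^{H_0}$ through $u$. The surjection $T_uP_2\to\bigoplus L_i$ remains surjective on $H_0$-invariants. So the smooth variety $R$ is transverse to the boundary at $u$, and therefore meets $P^\circ$. After translating by an element of $\Gamma$, we may assume that $R$ contains a point of $\Omega_2$.

It follows that $H_0=\langle z\rangle$, and so $H\subset N$. Moreover, $R$ maps into $\PP(V^z)$, because $\PP(V^z)$ is a connected component of the fixed locus of $z$ in $\PP(V)$. Thus $H$ fixes a point of $P^{ss}\cap\PP(V^z)$, namely the image of $u$. Since $P^{ss}\cap B=\varnothing$, we conclude that $H\subset T$.
\end{proof}

By Lemma \ref{lem:abelian} and the slice theorem, $X$ has abelian quotient singularities. An open subvariety of a global quotient is a global quotient. So $X$ is not one, by Proposition \ref{prop:open}.

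To obtain every larger dimension, take $X\times\PP^n$ with its open subvariety $X^\circ\times\PP^n$. Suppose the latter were $U/G$. A general fiber $U_t$ of $U\to\PP^n$ would be smooth, with $U_t/G=X^\circ$. A connected component of $U_t$ and its stabilizer would then contradict Proposition \ref{prop:open}. This completes the proof of Theorem \ref{thm:main}.\qed

\begin{remark}\label{rmk:monodromy}
The local class group at a singular point of $X^\circ$ is the character group of $\langle z\rangle$. A global section of $\sCl_{X^\circ}$ determines a locally constant character of $\langle z\rangle$ on the connected set $P^\circ\cap\PP(V^z)$. This character is invariant under conjugation by $w$, so it is trivial. Thus $\sCl_{X^\circ}$ has no non-zero global sections.
\end{remark}

\section{Threefolds: proof of Theorem \ref{thm:threefolds}}\label{sec:threefolds}

In this section the ground field is algebraically closed, of any characteristic. Let $X$ be quasi-projective with tame abelian quotient singularities, and let $\phi\colon\X\to X$ be its canonical stack \cite[\S3.1]{GS}. The stack $\X$ is smooth, and $\phi$ is an isomorphism in codimension one. \'Etale locally near a point $x$ we have $\X=[X'/H]$, where $X'$ is smooth and the stabilizer $H$ of $x$ is abelian of order prime to the characteristic.

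\subsection{Local class groups and vector bundles}\label{subsec:class}

We have $\Cl(X)=\Pic(\X)$, and the same holds after any \'etale base change. Hence $\sCl_X=R^1\phi_*\GG_m$, and (\ref{eq:leray}) comes from the Leray spectral sequence. Taking the action of $H$ on the fiber of a line bundle identifies both the stalk of $\sCl_X$ at $x$ and $\Cl(\widehat\OO_{X,x})$ with the character group of $H$ \cite[\S5]{GS}.

\begin{lemma}\label{lem:bundles}
Suppose $\sCl_X$ is generated by global sections. Then there are non-zero vector bundles $\E_1,\dots,\E_s$ on $\X$ such that every stabilizer $H$ acts on the fiber of $\E_i$ through a scalar character $\chi_i$, and $(\chi_1,\dots,\chi_s)\colon H\to\GG_m^s$ is injective.
\end{lemma}
\begin{proof}
Let $\gamma\in H^0(X,\sCl_X)$. The line bundles on $\X$ which represent $\gamma$ locally over $X$ form a $\GG_m$-gerbe on $X$. Its class $\alpha$ is torsion, because $\gamma$ is. On $\X$ there is a tautological $\alpha$-twisted line bundle $\mathcal L$.

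By Gabber's theorem \cite[Theorem 4.2.1]{CTS}, every torsion class in $H^2(X,\GG_m)$ on a quasi-projective variety comes from an Azumaya algebra. So there is a non-zero $\alpha$-twisted vector bundle $\mathcal F$ on $X$. Then $\mathcal L\otimes\phi^*\mathcal F^\vee$ is an untwisted vector bundle on $\X$, and the stabilizer of $x$ acts on its fiber through the character $\gamma_x$.

The locus where finitely many such characters are jointly injective is open. By hypothesis these loci cover $X$, so finitely many sections $\gamma$ suffice.
\end{proof}

\subsection{A Bertini lemma}

\begin{definition}
Let $B$ be a smooth variety. A quasi-finite morphism $Z\to B$ is \emph{versal} if the following holds for every closed point $x\in B$. The complete local rings of $Z$ at the points over $x$ have the form
\begin{equation}\label{eq:versal}
\widehat\OO_{B,x}[t]/(t^{d_i}+c_{i,1}t^{d_i-1}+\dots+c_{i,d_i}),\qquad c_{i,j}\in\mathfrak m_x,
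\end{equation}
and the $c_{i,j}$, for all $i$ and all $j\ge2$, are linearly independent in $\mathfrak m_x/\mathfrak m_x^2$.
\end{definition}

\begin{lemma}\label{lem:bertini}
Let $B$ be a smooth variety of dimension $n\le3$. Let $Q\to B$ be smooth of relative dimension $m\ge2$, with $Q$ locally closed in a projective space. Then the intersection $Z$ of $Q$ with $m$ general hypersurfaces of sufficiently large degree is versal over $B$.
\end{lemma}
\begin{proof}
Take the degree so large that the jets of order $5$ of the equations can be prescribed arbitrarily at any four distinct points.

For a fixed $q\in Q$, it takes $m+4$ conditions for $q$ to lie on $Z$ and for the Jacobian matrix along the fiber to have corank at least $2$. Since $\dim Q<m+4$, this happens nowhere for general equations. So at each point $q$ of $Z$ over $x$, some $m-1$ of the equations cut out a smooth relative curve. In a formal coordinate $t$ on this curve, the remaining equation is $\sum a_jt^j$, with $a_j\in\widehat\OO_{B,x}$. The fiber $Z_x$ has length at least $\ell$ at $q$ exactly when $a_0,\dots,a_{\ell-1}$ vanish at $x$.

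Now fix integers $\ell_1,\dots,\ell_b\ge2$ with $\delta=\sum(\ell_i-1)\le n+1$. Fix also $x\in B$ and distinct points $q_1,\dots,q_b\in Q_x$. Call a system of equations \emph{bad} for these data if it has corank at most $1$ at each $q_i$ and
\begin{itemize}
\item $Z_x$ has length at least $\ell_i$ at $q_i$, for every $i$, and
\item the $\delta$ covectors $da_{i,j}$, $0\le j\le \ell_i-2$, are linearly dependent at $x$.
\end{itemize}
This is a constructible condition on the jets at the $q_i$. At each $q_i$, once the $m-1$ chosen equations are fixed, the jet of the last equation on the relative curve is arbitrary. So the first requirement imposes $\sum(m-1+\ell_i)=bm+\delta$ conditions, and the second imposes $n-\delta+1$ more. The tuples $(x,q_1,\dots,q_b)$ vary in dimension only $bm+n$. General equations are therefore bad for no data.

Any $n+1$ covectors are dependent, so the case $\delta=n+1$ shows that the local lengths $d_i$ of each fiber are finite, with $\sum(d_i-1)\le n$. Weierstrass preparation gives the form (\ref{eq:versal}). Multiplying the last equation by a unit does not change the span of $da_{i,0},\dots,da_{i,d_i-2}$. This span is therefore that of the $dc_{i,j}$ with $j\ge2$. Taking $\ell_i=d_i$ at the non-reduced points of the fiber proves the required independence.
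\end{proof}

\subsection{Construction of the cover}

Let $X$ be as in Theorem \ref{thm:threefolds}, and let $\E_1,\dots,\E_s$ be as in Lemma \ref{lem:bundles}. Let $a$ be the least common multiple of the orders of the stabilizers, and put $A=\mu_a^s$.

\medskip
\textbf{(1: the ambient space)} The group $A$ acts, by scaling the $\E_i$, on the projective bundle
\[
\mathcal P=\PP\bigl((\OO\oplus\E_1\oplus\dots\oplus\E_s)^{\oplus4}\bigr)\longrightarrow\X .
\]
Let $m$ be its relative dimension, and let $Q$ be the coarse space of $[\mathcal P/A]$. A power of $\OO(1)$ descends to $Q$, so $Q$ is projective over $X$, as in the proof of \cite[Theorem 2.1]{KV}.

\'Etale locally on $X$ we have $\mathcal P=[(X'\times\PP^m)/H]$, where $H$ acts on $\PP^m$ through an injection $H\to A$. So locally $Q=X\times(\PP^m/A)$. Let $Q^\circ\subset Q$ be the open set given locally by the free locus of $A$ on $\PP^m$. It is smooth over $X$. The non-free locus has codimension at least $4$ in $\PP^m$, so $\dim(Q\smallsetminus Q^\circ)<m$.

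\medskip
\textbf{(2: slicing)} Stratify $X$ by the order of the stabilizer. The stratum through $x$ is locally the isomorphic image of $(X')^H$, so it is smooth. Let $Z\subset Q$ be cut out by $m$ general hypersurfaces of large degree. Then $Z\subset Q^\circ$. By Lemma \ref{lem:bertini}, $Z$ is versal over each component of each stratum. Applying the same lemma over a single smooth point of $X$, we may also assume that one fiber is reduced.

The morphism $Z\to X$ is proper, quasi-finite and surjective. It is a relative complete intersection in the smooth $X$-scheme $Q^\circ$. So it is finite, flat and generically \'etale, of some degree $d$.

Put $\Z=Z\times_X\X$, and let $\widetilde Z\subset\mathcal P$ be the preimage of $Z$. The local description shows that $\widetilde Z\to\Z$ is an $A$-torsor and that $\widetilde Z$ has trivial stabilizers.

\medskip
\textbf{(3: the Galois closure is smooth)} Over the \'etale locus of $\Z\to\X$, the orderings of the fibers form an $S_d$-torsor. Let $\Z'$ be the normalization of $\X$ in this torsor. It has an action of $S_d$ which permutes $d$ projections $\Z'\to\Z$.

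Let $R$ be the complete local ring of $X'$ at the point over $x$. Lifting the generators $t$ from the stratum through $x$, we see that $\Z\times_\X\Spec R$ is a disjoint union of schemes of the form (\ref{eq:versal}), with coefficients $c_{i,j}\in R$. The $c_{i,j}$ with $j\ge2$ have independent differentials, because their restrictions to $(X')^H$ do. Consider the splitting algebra
\[
R'=R[[t_{i,1},\dots,t_{i,d_i}]]_i\Big/\bigl(c_{i,j}-(-1)^je_j(t_{i,1},\dots,t_{i,d_i})\bigr)_{i,j},
\]
which is finite and flat over $R$. The linear parts of its relations are those of the elements $c_{i,1}+\sum_l t_{i,l}$ and of the $c_{i,j}$ with $j\ge2$. These are independent, so $R'$ is regular. Generically, $\Spec R'$ parametrizes orderings of the roots of each polynomial. Hence $\Z'\times_\X\Spec R$ is a disjoint union of copies of $\Spec R'$, and $\Z'$ is smooth.

\medskip
\textbf{(4: the quotient)} Let $U$ be the fiber product over $\Z'$ of the pullbacks of $\widetilde Z\to\Z$ along the $d$ projections. It is an $A^d$-torsor over $\Z'$, so it is smooth. The morphism $U\to\X$ is representable and factors through $\widetilde Z$, so $U$ has trivial stabilizers. Being finite over $X$, it is a quasi-projective scheme.

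The group $A\wr S_d$ acts on $U$ over $X$, and $U\to X$ is generically a torsor under it. Since $X$ is normal, $X=U/(A\wr S_d)$. Replacing $U$ by a connected component, and the group by the stabilizer of that component, proves Theorem \ref{thm:threefolds}.\qed

\end{document}
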